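\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage[all]{xy}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introA}{Theorem \ref{thm:main}}
\newtheorem*{introB}{Corollary \ref{cor:self-map}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\sm}{\wedge}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\title{Gamma families arising as root invariants of beta elements}
\author{Claude}
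\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $p\geq 11$ the Smith-Toda complex $V(2)$ has a Borel equivariant
lift with a self map that is $v_3$ on the underlying spectrum and $v_2$ on the
Tate construction. We use this to conclude that $\gamma_t$ lies in the root
invariant of $\beta_t$, up to a unit, whenever $t\not\equiv 0,1\pmod p$. This
confirms, for these elements, the prediction of Mahowald and Ravenel that the root
invariant carries $v_2$-periodic families to $v_3$-periodic families. For the
remaining $t$ we prove only that the root invariant lies in or beyond the stem of
$\gamma_t$.
\end{abstract}
\maketitle

\section{Introduction}
Mahowald's root invariant assigns to each nonzero $\alpha\in\pi_*S$ a coset
$R(\alpha)$ in the stable stems. Mahowald and Ravenel \cite{MR87,MR93}
conjectured that it converts $v_n$-periodic families into $v_{n+1}$-periodic ones.
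They proposed the iterated root invariants of $p^t$ as a homotopical counterpart
of the Greek letter elements of \cite{MRW}. For $p\geq5$ they showed that, up to
units,
\begin{equation}\label{eq:known}
\alpha_t\in R(p^t),\qquad \beta_t\in R(\alpha_t),\qquad \beta_1^p\in R(\beta_1).
\end{equation}
Sadofsky \cite{Sa} obtained further results on the image of $J$. Behrens \cite{Be}
computed the $BP$-root invariants of the divided alpha family, as well as
infinitely many root invariants of alpha elements at $p=3$.

The next case is the question of whether $R(\beta_t)$ contains Toda's element
$\gamma_t$ \cite{To}. The last formula in \eqref{eq:known} shows that it does not
when $t=1$. To our knowledge, the root invariants of an infinite $v_2$-periodic
family have not been determined at any prime. The main goal of this paper is to do
so for most of the beta family.

\begin{introA}
Let $p\geq 11$ and $t\geq1$. Then $|R(\beta_t)|\geq|\gamma_t|$. If
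$t\not\equiv0,1\pmod p$, then $R(\beta_t)$ contains a unit multiple of $\gamma_t$.
\end{introA}

Here $\gamma_t$ is formed using the $v_3$ self map of $V(2)$ constructed below.
Together with \eqref{eq:known}, the theorem exhibits $\gamma_t$ as a threefold
iterated root invariant of $p^t$ for these $t$. We do not decide the cases
$t\equiv0,1\pmod p$ with $t>1$, or the case $p=7$; see Remark \ref{rmk:remaining}.

Like Belmont and Shimomura \cite{BS}, we obtain infinite families from a self map. They prove that a
periodicity class survives in a small ring spectrum, by clearing the high
Adams-Novikov filtrations of a single stem, where the classes are multiples of
$\beta_1$. The ring structure then gives a self map and hence infinite families,
which they identify in a homotopy fixed point spectral sequence by means of a
congruence between $v_2$ and $\Delta$. Our argument has similar steps, for Borel
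equivariant spectra. Our congruence is $v_2\equiv -a^{p^2}v_3$, where $a$ is an
Euler class, and the class that has to survive is $v_2/a^{p^2}$.

\begin{introB}
There is a Borel equivariant spectrum $\tV$ with underlying spectrum $V(2)$, and a
self map of $\tV$ that induces $-v_3$ on the $BP$-homology of $V(2)$ and
multiplication by $v_2$ on the homotopy of the Tate construction.
\end{introB}

Iterating this map shows that $\beta_t$ becomes $\gamma_t$ on the bottom cell of
the appropriate stunted classifying spectrum. We must then show that $\gamma_t$ is
not killed by the higher cells. Unlike the corresponding step for $R(\alpha_t)$,
this involves possible sources on the Adams-Novikov 1-line. We control them with
the pole order bounds of Miller, Ravenel, and Wilson, applied to both components of
the mod $p$ reduction of $BP^*(B\Sigma_p)/(\text{transfer})$.

Several other ingredients are not new. The interpretation of root invariants as
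divisibility by Euler classes is due to Bruner and Greenlees \cite{BG}. The use of
the $p$-series to trade $v_n$ for $v_{n+1}$ appears in \cite{MR93,AMS,Be}.
Equivariant self maps whose underlying and geometric heights differ are studied by
Behrens and Carlisle \cite{BC}. The complex with $p$ cells behind Lemma
\ref{lem:may}(2) is the one used in Ravenel's method of infinite descent
\cite[Chapter 7]{Ra}.

The paper is arranged as follows. Section \ref{sec:notation} fixes notation and
states the results we quote. Section \ref{sec:stem} constructs $\tV$ and analyzes
the one stem that we need. Section \ref{sec:self-map} constructs the self map and
lifts $\beta_t$ to $\gamma_t$. Section \ref{sec:gamma} contains the algebra showing
that $\gamma_t$ is not killed, and Section \ref{sec:root} proves the main theorem.

\section{Notation and preliminaries}\label{sec:notation}
Fix $p\geq11$ and put $q=2p-2$. Spectra are $p$-complete, and equalities between
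homotopy classes or $\Ext$ classes are meant up to units. We use Araki's generators
$v_n\in BP_*$, with $v_0=p$, and write $I_n=(v_0,\dots,v_{n-1})$ and
$I=\bigcup I_n$. A class of degree $wq$ has \emph{weight} $w$. For a comodule $M$ we
write
\[ H^{s,w}(M)=\Ext^{s,wq}_{BP_*BP}(BP_*,M). \]
Given $t\geq1$, we set
\[ d=t(p+1)-1,\qquad k=tp^2-p-1,\qquad g=d+k=t(p^2+p+1)-p-2, \]
so that $\beta_t\in H^{2,d}(BP_*)$ and $\gamma_t\in H^{3,g}(BP_*)$.

Let $T$ be the $(q+1)$-skeleton of $V(1)$, with bottom cell $u:S^0\to T$, and let
$A_n=(T^{\sm n})_{h\Sigma_n}$. For $2\leq n<p$, the mod $p$ homology of $A_n$ has
basis $u^n$, $u^{n-1}\tau_0$, $u^{n-1}\tau_1$, $u^{n-2}\tau_0\tau_1$. Hence
$A_2\simeq V(1)$, and $u:A_n\to A_{n+1}$ is an equivalence for $2\leq n\leq p-2$.
We write $K=A_2$ and give it the product $A_2\sm A_2\to A_4\simeq A_2$. The homotopy
class $\beta_t$ is the projection of $v_2^t\in\pi_*K$ to the top cell. The homotopy
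class $\gamma_t$ is obtained in the same way from the $t$-th iterate of a $v_3$ self
map of $V(2)$. For any choice of self map, it is detected by
$\gamma_t\in H^{3,g}(BP_*)$.

Let $B_{-N}$ be the stunted classifying spectrum of $\Sigma_p$ with cells in the
dimensions $\geq -N$ that are congruent to $0$ or $-1$ modulo $q$. The unit of the
Tate construction gives compatible maps $S\to\Sigma B_{-N}$. By the Segal conjecture
\cite{AGM}, every nonzero $\alpha\in\pi_*S$ has nonzero image for large $N$.

\begin{definition}
Let $N$ be least such that $\alpha$ has nonzero image in $\pi_*\Sigma B_{-N}$. The
\emph{root invariant} $R(\alpha)$ is the set of lifts of this image to the bottom
cell $S^{1-N}$.
\end{definition}

It is convenient to embed $C_p$ in the circle, and to keep track of the action of
the roots of unity $\mu=\mu_{p-1}\subset\Z_p^\times$. Let
$BG=K(\Z_p,2)_{h\mu}$ and $H=C_p\rtimes\mu$. A \emph{$G$-spectrum} will mean a local
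system of $p$-complete spectra on $BG$, and ordinary spectra are regarded as
constant local systems. The maps $B\mu\to BG$ and $BH\to BG$ have $p$-complete
circles as fibers. Their fiberwise unreduced suspensions give invertible
$G$-spectra $S^L$ and $S^{L'}$, with Euler classes
\[ e:S^0\to S^L,\qquad e':S^0\to S^{L'}. \]
On the circle, $L$ is the tautological character and $L'$ is its $p$-th power. The
group $\mu$ acts on the homology of both spheres by the tautological character.

For a $G$-spectrum $Y$, set $F^iY=(Y\sm S^{-iL})^{hG}$. The class $e$ gives maps
$F^{i+1}Y\to F^iY$. Their colimit $F^{-\infty}Y$ is the Tate construction, and we put
$Q_iY=F^{-\infty}Y/F^iY$. The layers are
\begin{equation}\label{eq:layers}
F^iY/F^{i+1}Y=(Y\sm S^{-iL})^{h\mu},
\end{equation}
and they are summands of $\Sigma^{-2i}Y$.

Let $C$ be the cofiber of $e':S^{-L'}\to S^0$, so that $F^iC=(S^{-iL})^{hH}$. Its
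$i$-th layer is $S^{-2i}$ if $i\equiv0\pmod{p-1}$, is $S^{-2i-1}$ if
$i\equiv-1\pmod{p-1}$, and vanishes otherwise. The norm sequence identifies $Q_iC$
with the suspension of the $\mu$-invariant summand of a stunted lens spectrum. In
particular, for $j=k(p-1)$ we have
\begin{equation}\label{eq:stunted}
Q_{j-1}C=\Sigma B_{-kq+1},\qquad Q_jC=\Sigma B_{-kq},\qquad Q_{j+1}C=\Sigma B_{-kq-1},
\end{equation}
and the maps from $S$ to these spectra are induced by $S^0\to C$.

Under the Thom isomorphisms in $BP$-homology, $e$ and $e'$ become the coordinate $x$
and the series $[p](x)$. Put $a=x^{p-1}$, which has weight $-1$. Then
\[ BP_*Q_{l(p-1)}S=BP_*((a))/a^lBP_*[[a]], \]
where series are taken in the graded sense. The coaction is multiplicative. Modulo
$I$, and up to conjugation of the $t_n$, it sends $x$ to $\sum_n t_nx^{p^n}$.

Define $w_n\in BP_*[[a^{p^n}]]$ by the formal group sum
\[ w_nx^{p^n}={\sum_{i\geq n}}^F v_ix^{p^i}. \]
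Thus $w_0=[p](x)/x$, and $w_n\equiv v_n\pmod a$. Since $p$ is odd, the formal inverse
of $y$ is $-y$, and so
\begin{equation}\label{eq:w}
w_n\text{ is a unit multiple of }v_n+a^{p^n}w_{n+1}.
\end{equation}

The remainder of this section collects the facts about $\Ext$ that we use.

\begin{lemma}\label{lem:may}
Let $M$ be a comodule concentrated in integer weights $\geq0$.
\begin{enumerate}
\item $H^{s,w}(M)=0$ for $w<p(s-1)/2$.
\item Suppose $M$ is filtered by shifts of the subcomodule
$BP_*/I_3\{1,t_1,\dots,t_1^{p-1}\}$ of $BP_*BP/I_3$. Then $H^{s,w}(M)=0$ for
$w<p^2(s-2)/2$.
\item $H^{2p-1,\,p^2+p+2}(BP_*/I_3)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Filter by powers of $I$ and then by the May filtration \cite[\S3.2, \S4.4]{Ra}. The
resulting upper bound is the tensor product of the associated graded of $M$ with an
exterior algebra on classes $h_{i,j}$ and a polynomial algebra on classes $b_{i,j}$.
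Their bidegrees $(s,w)$ are $(1,p^j\frac{p^i-1}{p-1})$ and
$(2,p^{j+1}\frac{p^i-1}{p-1})$. All generators except $h_{1,0}$ have $w\geq ps/2$,
which gives (1).

In (2), the powers of $t_1$ cancel $h_{1,0}$ and $b_{1,0}$. The remaining generators,
other than $h_{1,1}$ and $h_{2,0}$, have $w\geq p^2s/2$.

For (3), consider a monomial of weight $p^2+p+2$. If it has a factor of weight at
least $p^2$, then it has $s\leq5$. Otherwise it involves only $h_{1,0}$, $h_{1,1}$,
$h_{2,0}$, and $b_{1,0}$. Such a monomial with $s=2p-1$ has weight at most $p^2+2$.
\end{proof}

\begin{theorem}[{Miller-Ravenel-Wilson \cite[\S4, \S5]{MRW}}]\label{thm:MRW}
~\begin{enumerate}
\item $H^{1,w}(v_1^{-1}BP_*/p^\infty)=0$ for $w\neq0$.
\item A homogeneous primitive of $v_2^{-1}BP_*/(p,v_1^\infty)$ with a pole of exact
order $r$ in $v_1$ has leading term a scalar multiple of some $v_2^m/v_1^r$. If
$m=sp^n\neq0$ with $p\nmid s$, then $r\leq p^n+p^{n-1}$.
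\item If the primitive lies in $BP_*/(p,v_1^\infty)$ and $m=p^n$, then $r\leq p^n$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{KS}; see also {\cite[\S6.3]{Ra}}]\label{thm:gamma}
Up to signs and powers of $v_3$, the image of $\gamma_t$ in $H^{3,g}(v_3^{-1}BP_*/I_3)$
is
\[ t(t^2-1)\,h_{3,0}h_{2,1}h_{1,2}\pm t(t-1)\,\zeta_3h_{2,1}h_{1,2}, \]
and the two classes shown are linearly independent. In particular, $\gamma_t$ has
nonzero image in $H^{3,g}(BP_*/I_3)$ if $t\not\equiv0,1\pmod p$.
\end{theorem}

\section{Calculations in the $(p+1)q$-stem}\label{sec:stem}
In this section we construct $\tV$ and study the stem of $v_2$ in a truncation of its
Tate construction. The main output is Proposition \ref{prop:injective}, which says
that this stem is detected by $BP$-homology.

\begin{lemma}\label{lem:xi}
There is a map of $G$-spectra $\xi:S^{p^2L-L'}\to K$ such that $e^{p^2}\xi=e'\cdot1$.
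Its Hurewicz image is $w_2$, and its underlying class is $v_2\in\pi_*K$.
\end{lemma}
\begin{proof}
Put $Y=K\sm S^{L'}$. We must lift $e'\cdot 1\in\pi_0F^0Y$ to $F^{p^2}Y$. By
\eqref{eq:layers}, the nonzero layers of $F^0Y/F^{p^2}Y$ are those with
$i=1+l(p-1)$ for $0\leq l\leq p$, and $\pi_0$ of the $l$-th one is $\pi_{lq}K$.

This group vanishes for $1\leq l\leq p$. Indeed, it can only be detected in
Adams-Novikov filtrations divisible by $q$. Filtration $0$ is $\F_p[v_2]$, and the
others vanish by Lemma \ref{lem:may}(1). The only obstruction therefore lies in
$\pi_0K=\F_p$. It is the linear coefficient of $[p](x)$, which is $p=0$.

The Hurewicz image of any lift is $[p](x)/x^{p^2}$, which equals $w_2$ modulo $I_2$.
Setting $a=0$ identifies the underlying class.
\end{proof}

Let $\tV$ be the cofiber of multiplication by $\xi$:
\begin{equation}\label{eq:V}
K\sm S^{p^2L-L'}\xrightarrow{\ \xi\ }K\xrightarrow{\ \eta\ }\tV
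\xrightarrow{\ \partial\ }\Sigma K\sm S^{p^2L-L'}.
\end{equation}
Its underlying spectrum is $V(2)$. Since $p-1$ divides $p^2-1$, the group $\mu$ acts
trivially on its homology. So the $i$-th layer of $\tV$ is $\Sigma^{-2i}V(2)$ when
$p-1$ divides $i$, and is zero otherwise.

\begin{lemma}\label{lem:BPV}
The comodule $N_l=BP_*Q_{l(p-1)}\tV$ is the cokernel of $w_2$ on
$(BP_*/I_2)((a))/a^l(BP_*/I_2)[[a]]$. It is filtered with quotients $a^mBP_*/I_3$ for
$m<l$, and $v_2$ acts on it as $-a^{p^2}w_3$.
\end{lemma}
\begin{proof}
Multiplication by $w_2$ is injective because it is $v_2$ on the associated graded for
the $a$-adic filtration. Now use \eqref{eq:V} and \eqref{eq:w}.
\end{proof}

From now on, let $J=p^2(p-1)$.

\begin{proposition}\label{prop:injective}
The Hurewicz map $\pi_{(p+1)q}Q_J\tV\to N_{p^2}$ is injective.
\end{proposition}
\begin{proof}
By sparseness, it suffices to show that $H^{lq,\,p+1+l}(N_{p^2})=0$ for all $l\geq1$.
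We use the exact sequence
\[ 0\to a^{p^2}BP_*/I_3\to N_{p^2+1}\to N_{p^2}\to0. \]

\emph{The middle term:} For $i\leq p$, the classes $a^{pi-m}$ with $0\leq m\leq p-1$
span a subquotient of $N_{p^2+1}$, free over $BP_*/I_3$. These subquotients filter
$N_{p^2+1}$. The coaction sends $a^{pi-m}$ to $a^{pi}(a^{-1}\pm t_1)^m$ modulo
$a^{pi+1}$, so each of them has the form in Lemma \ref{lem:may}(2). The lowest weight in
$N_{p^2+1}$ is $-p^2$, and
\[ p^2+p+1+l<p^2(lq-2)/2. \]
Hence $H^{lq,\,p+1+l}(N_{p^2+1})=0$.

\emph{The left term:} We need $H^{lq+1,\,p^2+p+1+l}(BP_*/I_3)=0$. For $l=1$ this is Lemma
\ref{lem:may}(3). For $l\geq2$ it follows from Lemma \ref{lem:may}(1), since
$p^2+p+1+l<lp(p-1)$.
\end{proof}

\section{Survival of $v_2/a^{p^2}$}\label{sec:self-map}
In this section we divide $v_2$ by $a^{p^2}$ in $\tV$ and take powers of the quotient.
For the latter we need a product.

\begin{lemma}\label{lem:ring}
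The $G$-spectrum $\tV$ has a unital product, up to homotopy, for which
$\eta:K\to\tV$ is multiplicative.
\end{lemma}
\begin{proof}
The spectra $A_n$ form the free $E_\infty$-algebra $A$ on $T$ in graded $G$-spectra,
with $T$ in grading $1$. Let $\mathcal{L}$ be the free $A$-module on $S^{p^2L-L'}$,
placed in grading $2$. Then $\xi$ defines a map $\mathcal{L}\to A$, whose cofiber we
call $A/\xi$.

Form the extended square $\Sym^2(A/\xi)$ in $A$-modules. Since $2$ is invertible, it has
a filtration with quotients $A$, $\Sigma\mathcal{L}$, and $\Sym^2(\Sigma\mathcal{L})$.
The last of these vanishes, because the underlying sphere of $\Sigma S^{p^2L-L'}$ has
odd dimension. Multiplication by the unit is therefore an equivalence
$A/\xi\to\Sym^2(A/\xi)$. This gives a unital product
\[ A/\xi\otimes_AA/\xi\to\Sym^2(A/\xi)\simeq A/\xi, \]
which extends the product on $A$.

In grading $n$, the module $A/\xi$ is the cofiber of $\xi:A_{n-2}\sm S^{p^2L-L'}\to A_n$.
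Thus $(A/\xi)_4\simeq\tV$. Since $8<p$, the map $u^4:(A/\xi)_4\to(A/\xi)_8$ is an
equivalence. The required product is
$(A/\xi)_4\sm(A/\xi)_4\to(A/\xi)_8\simeq(A/\xi)_4$.
\end{proof}

\begin{theorem}\label{thm:vbar}
The image of $v_2\in\pi_*K$ in $\pi_*F^{-\infty}\tV$ lifts to a class
$\bar v\in\pi_{(p+1)q}F^J\tV$. The class in $\pi_*V(2)$ underlying $\bar v$ has Hurewicz
image $-v_3$.
\end{theorem}
\begin{proof}
The obstruction to a lift is the image of $v_2$ in $\pi_{(p+1)q}Q_J\tV$. By Lemma
\ref{lem:BPV}, its Hurewicz image is $-a^{p^2}w_3$, which is zero in $N_{p^2}$. So the
obstruction vanishes by Proposition \ref{prop:injective}. In $N_{p^2+1}$ we have
$v_2=-a^{p^2}v_3$, and the $BP$-homology of the $J$-th layer injects into $N_{p^2+1}$.
This identifies the underlying class.
\end{proof}

\begin{corollary}\label{cor:self-map}
There is a self map $\Sigma^{(p+1)q}S^{JL}\sm\tV\to\tV$ that induces $-v_3$ on the
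$BP$-homology of the underlying spectrum $V(2)$, and multiplication by $v_2$ on
$\pi_*F^{-\infty}\tV$.
\end{corollary}
\begin{proof}
Multiply by $\bar v$, using Lemma \ref{lem:ring}. Passing to underlying spectra and
inverting $e$ both preserve products.
\end{proof}

We use the underlying self map of $V(2)$ to define $\gamma_t\in\pi_*S$.

\begin{theorem}\label{thm:lift}
For all $t\geq1$, the image of $\beta_t$ in $\pi_*\Sigma B_{-kq}$ equals the image of
$\gamma_t$ under the inclusion of the bottom cell $\iota:S^{1-kq}\to\Sigma B_{-kq}$.
\end{theorem}
\begin{proof}
Applying the self map $t$ times to the unit gives a class $\bar v^t\in\pi_*F^{tJ}\tV$.
Because $\eta$ is multiplicative, its image in $\pi_*F^{-\infty}\tV$ is $\eta(v_2^t)$.

The relation $e^{p^2}\xi=e'\cdot1$ gives a map of cofiber sequences
\[ \xymatrix{
K\sm S^{-L'}\ar[r]^-{\xi}\ar@{=}[d] & K\sm S^{-p^2L}\ar[r]^-{\eta}\ar[d]^{e^{p^2}} &
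\tV\sm S^{-p^2L}\ar[r]^-{\partial}\ar[d]^{\rho} & \Sigma K\sm S^{-L'}\ar@{=}[d]\\
K\sm S^{-L'}\ar[r]^-{e'} & K\ar[r] & K\sm C\ar[r] & \Sigma K\sm S^{-L'}.
} \]
Put $j=k(p-1)$, and note that $tJ-p^2=j-1$. So we obtain a class
\[ y=\rho(\bar v^t)\in\pi_*F^{j-1}(K\sm C). \]
By the middle square, $y$ maps to the image of $v_2^t$ in $\pi_*F^{-\infty}(K\sm C)$.

The map $K\sm C\to\Sigma K\sm S^{-L'}$ identifies the $(j-1)$-st layer of $K\sm C$ with
$\Sigma^{1-kq}K$. By the right square, the image of $y$ in this layer is the class
underlying $\partial(\bar v^t)$. Hence that class, included along the bottom layer of
$Q_j(K\sm C)$, is the image of $v_2^t$.

Finally, apply the projection $K\to S^{q+2}$ onto the top cell. It sends $v_2^t$ to
$\beta_t$, and it sends the class underlying $\partial(\bar v^t)$ to $\gamma_t$. The
result follows from \eqref{eq:stunted}.
\end{proof}

\section{Survival of gamma elements}\label{sec:gamma}
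Our goal in this section is to show that the higher cells of $B_{-kq}$ cannot kill
$\gamma_t$ on the Adams-Novikov $E_2$ page. Throughout, we assume that
$t\not\equiv1\pmod p$. In particular $t\geq2$, and so $g\geq tp^2$.

By \eqref{eq:w}, the ring $\cA=BP_*[[a]]/(w_0)$ is $BP_*[[a]]/(p+aw_1)$. The sequence
$(a,w_1)$ is regular on $\cA$, with $\cA/a=BP_*/p$ and $\cA/(a,w_1)=BP_*/I_2$. Since
$aw_1=-p$ is primitive, the coaction multiplies each of $a$ and $w_1$ by a series of the
form $1+O(a)$. The cofiber sequence defining $C$ shows that
\[ \cM:=BP_*Q_{j-1}C=\cA[1/a]/a^k\cA,\qquad BP_*Q_{j+1}C=\cA[1/a]/a^{k+1}\cA, \]
where $j=k(p-1)$. Let $\delta_a$ and $\delta_0$ be the connecting maps of the sequences
\begin{gather*}
0\to a^kBP_*/p\to\cA[1/a]/a^{k+1}\cA\to\cM\to0,\\
0\to BP_*\xrightarrow{\ p\ }BP_*\to BP_*/p\to0.
\end{gather*}
We will prove the following at the end of the section.

\begin{proposition}\label{prop:transfer}
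If $t\not\equiv1\pmod p$, then the composite
\[ H^{1,d}(\cM)\xrightarrow{\ \delta_a\ }H^{2,g}(BP_*/p)\xrightarrow{\ \delta_0\ }
H^{3,g}(BP_*)\to H^{3,g}(BP_*/I_3) \]
is zero.
\end{proposition}

We first replace the source by a group of primitives. Consider the exact sequence
\[ 0\to\cM\to\cA[1/p]/a^k\cA[1/w_1]\to\cN\to0,\qquad
\cN=\cA[1/p]\big/\big(a^k\cA[1/w_1]+\cA[1/a]\big), \]
and let $\delta_1$ be its connecting map.

\begin{lemma}\label{lem:onto}
The map $\delta_1:H^{0,d}(\cN)\to H^{1,d}(\cM)$ is surjective.
\end{lemma}
\begin{proof}
In $\cA[1/w_1]$, the elements $a$ and $p$ differ by a unit. The natural map
$v_1^{-1}BP_*/p^n\to\cA[1/w_1]/p^n$ is an isomorphism for $n=1$, and hence for all $n$.
So division by $p^k$ identifies the middle term of the sequence with
$v_1^{-1}BP_*/p^\infty$. Apply Theorem \ref{thm:MRW}(1).
\end{proof}

Let $\Theta:H^{0,d}(\cN)\to H^{3,g}(BP_*/I_3)$ be $\delta_1$ followed by the composite in
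Proposition \ref{prop:transfer}. Every $\psi\in\cN$ is uniquely a finite sum
\begin{equation}\label{eq:expansion}
\psi=\sum_{c,i\geq1}a^{k-c}w_1^{-i}f_{c,i},
\end{equation}
where $f_{c,i}$ is a polynomial in $v_2,v_3,\dots$ with coefficients in
$\{0,\dots,p-1\}$. We say that $(c,i)$ \emph{occurs} in $\psi$ if $f_{c,i}\neq0$. The
next three lemmas bound the pairs that can occur.

\begin{lemma}\label{lem:p}
If $\psi\in H^{0,d}(\cN)$, then $p\psi=0$. Consequently, every $(c,i)$ that occurs in
$\psi$ has $c=1$ or $i=1$.
\end{lemma}
\begin{proof}
The Adams operation $\Psi^{1+p}$ of $BP$ fixes all primitives. It acts on $BP_{2m}$ by
$(1+p)^m$. It sends $x$ to $(1+p)^{-1}[1+p](x)$, which equals $(1+p)^{-1}x$ modulo
$[p](x)$. Hence it acts on the weight $d$ part of $\cN$ by $(1+p)^{(p-1)d}$. Since
$d\equiv t-1\not\equiv0\pmod p$, the number $(1+p)^{(p-1)d}-1$ is a unit multiple of $p$.
This proves the first claim.

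The kernel of $p=-aw_1$ on $\cN$ is the image of
$a^{k-1}\cA[1/w_1]+w_1^{-1}\cA[1/a]$, which gives the second.
\end{proof}

\begin{lemma}\label{lem:c}
If $(c,1)$ occurs in $\psi\in H^{0,d}(\cN)$, then $c\leq3t$.
\end{lemma}
\begin{proof}
Take $c$ maximal, and assume that $r=c-1$ is positive. Let $\cA_1=\cA/w_1$. By
\eqref{eq:w} we have
\[ \cA_1=(BP_*/p)[[a]]/(v_1+a^pw_2). \]
Discard the terms of $\psi$ with $c=1$, which span a subcomodule, and multiply a
representative of what remains by $p$. By Lemma \ref{lem:p}, this yields a primitive
$\phi\in\cA_1[1/a]/a^k\cA_1$ of weight $d$, whose lowest term involves $a^{k-r}$.

Since $\cA_1$ has characteristic $p$, the power $\phi^p$ is a primitive of
$\cA_1[1/a]/a^{pk}\cA_1$. Recall that $w_2$ is a series in $a^p$. So $\cA_1$ is free on
$1,a,\dots,a^{p-1}$ over the subring
\[ \mathcal{B}=(BP_*/p)[[a^p]]/(v_1+a^pw_2), \]
and $\phi^p$ lies in $\mathcal{B}[a^{-p}]/a^{pk}\mathcal{B}$.

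After inverting $v_2$, the elements $a^p$ and $v_1$ differ by a unit modulo any power of
$a^p$. The map $v_2^{-1}BP_*/(p,v_1^n)\to v_2^{-1}\mathcal{B}/a^{pn}$ is an isomorphism
for $n=1$, and hence for all $n$. Therefore $\phi^p/v_1^k$ is a primitive of
$v_2^{-1}BP_*/(p,v_1^\infty)$. It has weight $pd-k=tp+1$ and a pole of exact order $r$.

Its leading term is a multiple of $v_2^m/v_1^r$, where $(p+1)m=tp+1+r$. In particular
$m>0$. Theorem \ref{thm:MRW}(2) gives
\[ r\leq(1+1/p)m=(tp+1+r)/p. \]
Thus $r\leq(tp+1)/(p-1)\leq2t$.
\end{proof}

\begin{lemma}\label{lem:i}
Let $\psi\in H^{0,d}(\cN)$. After subtracting an element of $\ker\Theta$, we may assume
that every $(1,i)$ occurring in $\psi$ satisfies $i\leq1+g/(2p-1)$.
\end{lemma}
\begin{proof}
Take $i$ maximal, and assume that $r=i-1$ is positive. The terms with $i=1$ span the image
of $p^{-1}\cA[1/a]$, which is a subcomodule. Discard them and multiply by $a^{1-k}v_1$. By
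Lemma \ref{lem:p}, this yields a primitive of $BP_*/(p,v_1^\infty)$ of weight $g$, with a
pole of exact order $r$. Its leading term is a multiple of $v_2^m/v_1^r$, where
$(p+1)m=g+r$.

\emph{Case 1: $m$ is not a power of $p$.} Theorem \ref{thm:MRW}(2) gives
\[ r\leq\tfrac12(1+1/p)m=(g+r)/2p, \]
so $r\leq g/(2p-1)$ as required.

\emph{Case 2: $m=p^n$.} Then $r\leq p^n$ by Theorem \ref{thm:MRW}(3), and
$g=p^{n+1}+(p^n-r)$. Modulo $p^2+p+1$, we have $g\equiv-p-2$, while $p^{n+1}$ is
congruent to $1$, $p$, or $-p-1$. So $p^n-r$ is neither $0$ nor $1$, and
$l:=p^n-i$ is positive. The element
\[ \psi_0=a^{k-1}v_2^{p^n}/v_1^i \]
is a primitive of $\cN$. Subtracting a multiple of it from $\psi$ lowers the maximal $i$.
By induction, it suffices to show that $\Theta(\psi_0)=0$.

The class $\delta_1\psi_0$ comes from the subcomodule $a^{k-1}BP_*/p$ of $\cM$. There it
equals $v_1^lb$, where $b\in H^{1,*}(BP_*/p)$ is the boundary of $v_2^{p^n}/v_1^{p^n}$. On
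this subcomodule, $\delta_0\delta_a$ is the Yoneda product with an element of
$\Ext^{2,q}(BP_*/p,BP_*)$. That group is spanned by $\alpha_1\delta_0$, because
$H^{1,1}(BP_*)=\F_p\{\alpha_1\}$ and $H^{2,1}(BP_*)=0$. The Bockstein is a derivation
modulo $p$, with $\delta_0v_1=\alpha_1$, and $\alpha_1^2=0$. Hence, modulo $p$,
\[ \alpha_1\delta_0(v_1^lb)=v_1^l\alpha_1\delta_0(b). \]
This vanishes modulo $I_3$, since $l\geq1$.
\end{proof}

We now convert these bounds into divisibility. The $I$-adic associated graded of $\cA$ is
the domain $\F_p[w_1,v_2,v_3,\dots][[a]]$, where we use the same names for initial forms.
So the $I$-adic order extends to $\cA[1/p]$. The element $a$ has order $0$, and
$p,w_1,v_2,v_3,\dots$ have order $1$. The coaction does not decrease order. In each of the
subquotients of $\cA[1/p]$ above, the order of an element is the least order of a monomial
in its expansion.

\begin{lemma}\label{lem:order}
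If $\psi\in H^{0,d}(\cN)$ is nonzero of order $M$, then $(p+1)M=g-c-pi$ for some $(c,i)$
that occurs in $\psi$.
\end{lemma}
\begin{proof}
The monomials of order $M$ in \eqref{eq:expansion} form a primitive of the associated
graded comodule. Among them, take $c$ maximal and then $i$ maximal. Let
$f\in\F_p[v_2,v_3,\dots]$ be the corresponding coefficient, which is homogeneous of
polynomial degree $M+i$.

The coaction does not increase either pole order. So $f$ is primitive for the coaction on
the associated graded of $BP_*/I_2$, which is given by
\[ v_n\mapsto\sum_{m=2}^nv_m\,t_{n-m}^{p^m}. \]
Setting $v_m=0$ for $m\geq3$ in the result, we find that
\[ f(v_2,v_2t_1^{p^2},v_2t_2^{p^2},\dots)=f(v_2,0,0,\dots). \]
Hence $f$ is a scalar multiple of $v_2^{M+i}$. Comparing weights gives
$d=-(k-c)-i+(p+1)(M+i)$, which is the stated formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
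By Lemma \ref{lem:onto}, it suffices to show that $\Theta(\psi)=0$ for all
$\psi\in H^{0,d}(\cN)$. We may assume that $\psi$ is nonzero and satisfies the bound in
Lemma \ref{lem:i}. By Lemmas \ref{lem:p} and \ref{lem:c}, every $(c,i)$ that occurs then
has
\[ c+pi\leq\max\Big(3t+p,\ 1+p+\frac{pg}{2p-1}\Big)\leq\frac{2g}{3}. \]
Here we used $g\geq tp^2$, $t\geq2$, and $p\geq11$. By Lemma \ref{lem:order}, the order $M$
of $\psi$ satisfies
\[ (p+1)M\geq g/3\geq tp^2/3>(p+1)t. \]
Thus $M\geq t+1$.

Compute the connecting maps in the cobar complex, lifting each cochain monomial by monomial.
The maps $\delta_1$ and $\delta_a$ do not decrease order, and $\delta_0$ decreases it by at
most one. So $\delta_0\delta_a\delta_1\psi$ is represented by a cocycle of weight $g$ with
coefficients in $I^t$. Every monomial of $I^t$ that is nonzero modulo $I_3$ has weight at
least $t(p^2+p+1)$, which exceeds $g$. The cocycle therefore vanishes modulo $I_3$.
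\end{proof}

\section{Root invariants of the beta family}\label{sec:root}
We now combine the two preceding sections.

\begin{theorem}\label{thm:main}
Let $p\geq11$ and $t\geq1$. Then $|R(\beta_t)|\geq|\gamma_t|$. If
$t\not\equiv0,1\pmod p$, then $R(\beta_t)$ contains a unit multiple of $\gamma_t$.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:lift}, the image of $\beta_t$ in $\pi_*\Sigma B_{-kq}$ is
$\iota(\gamma_t)$. So $\beta_t$ maps to zero in $\pi_*\Sigma B_{-kq+1}$, which proves the
inequality. For the second statement, it remains to show that $\iota(\gamma_t)\neq0$.

Suppose that $\iota(\gamma_t)=0$. Then $\gamma_t$ is the image of a class
$z\in\pi_{dq-1}\Sigma B_{-kq+1}$ under the attaching map to the bottom cell. This attaching
map factors as
\[ \Sigma B_{-kq+1}\longrightarrow\Sigma^{1-kq}S/p\longrightarrow S^{2-kq}. \]
The first map is the boundary map of the cofiber sequence
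\[ \Sigma^{-kq}S/p\to\Sigma B_{-kq-1}\to\Sigma B_{-kq+1}, \]
and the second is the projection onto the top cell. Both maps are zero in $BP$-homology,
and the associated connecting maps are $\delta_a$ and $\delta_0$.

Since $z$ has odd degree, it has positive Adams-Novikov filtration. It determines a class
$\bar z\in H^{1,d}(\cM)$, possibly zero. No differential hits filtration $3$, so the
Geometric Boundary Theorem \cite[Theorem 2.3.4]{Ra} gives
\[ \gamma_t=\delta_0\delta_a\bar z\quad\text{in }H^{3,g}(BP_*). \]
The right side vanishes modulo $I_3$ by Proposition \ref{prop:transfer}. The left side does
not, by Theorem \ref{thm:gamma}. This is a contradiction.
\end{proof}

Since $\gamma_t$ factors through $V(2)$, it is $v_2$-torsion, as the Mahowald-Ravenel
conjecture predicts. Its stem is $p|\beta_t|+(t-1)q-1$. So for $t\geq2$, the inequality in
Theorem \ref{thm:main} is stronger than the general bound $|R(\alpha)|\geq p|\alpha|$
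\cite{MR93}.

\begin{remark}\label{rmk:remaining}
Theorem \ref{thm:lift} holds for every $t$, so in the remaining cases the only question is
whether $\iota(\gamma_t)$ is nonzero. For $t=1$ it is zero, since
$R(\beta_1)\ni\beta_1^p$ lies in stem $|\gamma_1|+1$.

For $t\equiv0\pmod p$, Proposition \ref{prop:transfer} still holds, but Theorem
\ref{thm:gamma} no longer detects $\gamma_t$. For $t\equiv1\pmod p$ we also lose Lemma
\ref{lem:p}, and one would have to study primitives of $\cN$ of higher order. The hypothesis
$p\geq11$ enters essentially in Lemma \ref{lem:ring}, which uses the eighth symmetric power
of $T$.

Angeltveit \cite{An} has recently shown that $V(4)$ exists for $p\geq11$, so one can also ask
whether $\delta_t\in R(\gamma_t)$. The analogue of Section \ref{sec:gamma} would then involve
sources on the Adams-Novikov 2-line, and we do not address it.
\end{remark}

\end{document}
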